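# A short proof of Artin's conjecture on supersingular K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that supersingular K3 surfaces have Picard number 22, and that K3 surfaces over finite fields satisfy the Tate conjecture. The proof is the same in every characteristic. It uses no Kuga–Satake construction, Shimura varieties, automorphic forms, $p$-adic Hodge theory or degenerations.

## 1. Introduction

A K3 surface over an algebraically closed field of characteristic $p>0$ is *supersingular* if its formal Brauer group has infinite height. Equivalently [AM], all slopes of Frobenius on $H^2_{\rm cris}$ equal $1$. Artin [A] conjectured the following.

**Theorem A.** *Every supersingular K3 surface has Picard number $22$.*

The main theorem of Maulik [Ma] is this statement for surfaces with a polarization of degree $2d$, when $p>2d+4$ or, assuming semistable reduction, when $p\ge5$ and $p\nmid 2d$. We prove Theorem A with no restriction, by deducing it from the following form of the Tate conjecture.

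**Theorem B.** *Let $X$ be a K3 surface over $\overline{\mathbb F}_q$, defined over $\mathbb F_q$. Its Picard number equals the number of eigenvalues of Frobenius on $H^2(X,\mathbb Q_\ell(1))$, counted with multiplicity, that are roots of unity.*

### Previous proofs

Both theorems are known. The early cases were elliptic surfaces [ASD, A], supersingular surfaces of degree two [RZS], and surfaces of finite height with $p\geq5$ [NO].

Maulik's proof uses Borcherds products, the minimal model program, the Kuga–Satake construction and integral $p$-adic Hodge theory. Charles [C1] extended the result to all $p\geq 5$. Madapusi Pera [MP] treated all odd $p$ using integral models of Shimura varieties. For $p=2$ see [KMP] and [IIK].

The simplest proof I know is the second proof of Charles [C2], which builds on Artin–Swinnerton-Dyer [ASD] and Lieblich–Maulik–Snowden [LMS]. A non-algebraic Tate class gives infinitely many moduli spaces of twisted sheaves over one finite field, and this contradicts a finiteness theorem. The argument is short if the Picard number is already known to be at least two. In general it assumes $p\geq5$ and needs two more steps:

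- a lattice-theoretic "Zarhin trick", which produces big line bundles of bounded degree on four-dimensional moduli spaces;
- a finiteness theorem for these fourfolds, proved with the Kuga–Satake construction in mixed characteristic.

Charles remarks in [C2, §1.1] that he had hoped to avoid Kuga–Satake varieties.

### What is new

We keep the strategy of [ASD, LMS, C2], including Charles's idea of using birational boundedness in higher dimension, and we eliminate both of those steps.

Let $\gamma$ be a Tate class orthogonal to all divisors. We use the moduli space of twisted sheaves with Mukai vector $(\ell^n,\gamma,0)$. On it we take the Donaldson class $\mu(H)$ of a fixed polarization $H$ of $X$.

- This class is integral and its degree is independent of $n$, so no Zarhin trick is needed.
- It is nef in characteristic $p$, by an elementary argument with division algebras (§3).
- Because it is nef, birational boundedness follows from a count of sections (§2).

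To my knowledge, this is the first proof of either theorem in full that avoids the Kuga–Satake construction. We do not even assume that Frobenius is semisimple.

Several ingredients have classical models. Proposition 1 is a version of the birationality step in Matsusaka's big theorem [LM], and it counts sections with a valuation as in Okounkov [O]. Lemma 3 is a special case of Bogomolov's inequality for strongly semistable bundles (see [La1]), proved here with Tsen's norm argument. Positivity of the Donaldson class for untwisted sheaves over $\mathbb C$ is due to Le Potier and J. Li (see [HL, Ch. 8]). The discriminant computation in §5 is of the kind used in [LMS, C2].

### Results used

We use standard algebraic geometry, including the Weil conjectures and Kawamata–Viehweg vanishing over $\mathbb C$. We also quote four results, stated precisely where they are needed:

- **(Q1)** Deligne's lifting theorem;
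- **(Q2)** the existence of moduli spaces of stable twisted sheaves;
- **(Q3)** Yoshioka's description of these spaces over $\mathbb C$;
- **(Q4)** Artin's theorem that the Picard number is constant in supersingular families.

The first three are also inputs to [C2]. The last serves only to pass from finite fields to arbitrary fields.

## 2. Birational boundedness

Fix integers $N\ge2$ and $V\geq1$. Let $Y$ be a smooth connected projective variety of dimension $N$ over an algebraically closed field $k$, and let $L$ be a line bundle on $Y$. We say that $(Y,L)$ has *type $(N,V)$* if
$$L\text{ is nef},\qquad L^N=V,\qquad h^0(mL)\ge Vm^N/N!\quad\text{for all }m\ge1 .$$

**Proposition 1.** *There is an integer $m_1$, depending only on $N$ and $V$, with the following property. For every pair of type $(N,V)$, the system $|m_1L|$ maps $Y$ birationally onto a variety of degree at most $m_1^NV$, in a projective space of dimension at most $m_1^NV+N$.*

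*Proof.* Let $\phi_m:Y\dashrightarrow Z_m$ be the map given by $|mL|$ onto the closure of its image, and put $j=\dim Z_m$.

*Upper bound for the degree.* On the blow-up of the base ideal, write $mL=P+E$. Here $P$ is the pullback of the hyperplane class and $E$ is effective. Since $P$ and $L$ are nef, $P^jL^{N-j}\le m^jV$.

By the projection formula, $P^jL^{N-j}=e_m\deg Z_m$ for an integer $e_m$, and $e_m=\deg\phi_m$ if $j=N$. Since $L$ is big, some multiple $aL$ on the blow-up is the sum of an ample divisor $A$ and an effective divisor. Hence $P^j(aL)^{N-j}\ge P^jA^{N-j}>0$, and so $e_m\ge1$.

The degree of a nondegenerate variety exceeds its codimension. We therefore obtain
$$e_m\deg Z_m\le m^jV,\qquad h^0(mL)\le \deg Z_m+j\le m^jV+N. \tag{1}$$
Fix $m_0$ with $Vm_0^N/N!>m_0^{N-1}V+N$. Then (1) forces $\dim Z_{m_0}=N$.

*Lower bound for the degree.* Choose $s_0,\dots,s_N\in H^0(m_0L)$ such that the functions $t_i=s_i/s_0$, $1\le i\le N$, form a transcendence basis of $k(Y)$. Taking the lexicographically least exponent of a polynomial defines a valuation on $k(t_1,\dots,t_N)$, with value group $\mathbb Z^N$ and residue field $k$.

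Extend it to a valuation $\nu$ of $k(Y)$. The new value group $\Gamma$ contains $\mathbb Z^N$ with finite index, and the residue field is still $k$. So for any $m$, Gaussian elimination gives a basis $\sigma_1,\dots,\sigma_h$ of $H^0(mL)$ for which the values $\nu_i=\nu(\sigma_i/\sigma_1)$ are distinct.

Put $m_1=m+Nm_0$. For a positive integer $a$ prime to $[\Gamma:\mathbb Z^N]$, consider the $ha^N$ sections
$$\sigma_i^{\,a}\prod_{\lambda=1}^N s_\lambda^{u_\lambda}s_0^{a-u_\lambda},\qquad 1\le i\le h,\quad u\in\{0,\dots,a-1\}^N .$$
Each is a product of $a$ sections of $m_1L$. After division by $\sigma_1^as_0^{aN}$, their valuations are $a\nu_i+u$.

These valuations are distinct. Indeed, suppose $a\nu_i+u=a\nu_{i'}+u'$. By the choice of $a$ we have $\nu_i-\nu_{i'}\in\mathbb Z^N$. Hence $u\equiv u' \pmod a$, so $u=u'$ and $i=i'$.

The sections are therefore linearly independent. Thus the Hilbert function of $Z_{m_1}$ at $a$ is at least $ha^N$ for infinitely many $a$. It follows that $\dim Z_{m_1}=N$ and
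$$\deg Z_{m_1}\ge N!\,h\ge m^NV.$$

Comparing with (1) gives $\deg\phi_{m_1}\le(1+Nm_0/m)^N$. Choose $m$ so that the right side is less than $2$. Then $\phi_{m_1}$ is birational, and (1) gives the stated bounds. ∎

**Corollary 2.** *Let $(Y_n,L_n)$ be an infinite sequence of pairs of type $(N,V)$ over $\overline{\mathbb F}_q$. Suppose that all are defined over $\mathbb F_q$ and that each $Y_n$ has trivial canonical bundle. After passing to a subsequence:*

1. *the $Y_n$ are birational to one another over $\mathbb F_q$;*
2. *the groups $\mathrm{NS}(Y_n)$, with the forms $b_n(D,D')=D\cdot D'\cdot L_n^{N-2}$, are isometric to one another.*

*Proof.* A projective space has only finitely many subvarieties of bounded degree defined over $\mathbb F_q$, because there are only finitely many possible Chow forms. So we may assume that all the systems $|m_1L_n|$ have the same image $Z$. This proves the first assertion.

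A birational map $g$ between smooth projective varieties with trivial canonical bundle is an isomorphism in codimension one. Indeed, its domain $U$ has complement of codimension at least two, so the pullback of a volume form extends to a volume form. Thus $g|_U$ is étale and birational, hence an open immersion. The same applies to $g^{-1}$.

The birational maps $Y_n\dashrightarrow Y_1$ over $Z$ therefore identify Picard groups and complete linear systems. They identify Néron–Severi groups too, since $\mathrm{Pic}^0$ is the maximal divisible subgroup of $\mathrm{Pic}$. The moving parts of the systems $|m_1L_n|$ are determined by the maps to $Z$, so they all correspond to one big class $P$ on $Y_1$.

Choose very ample divisors $A_1,\dots,A_s$ that generate $\mathrm{NS}(Y_1)$, and $a>0$ such that every class $aP-A_i$ is effective. On $Y_n$, the class $am_1L_n-A_i$ is then effective. Moreover $|A_i|$ has no fixed component on $Y_n$, so $b_n(A_i,E)\ge0$ for every effective divisor $E$. Hence
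$$0\le b_n(A_i,A_j)\le am_1\,A_i\cdot L_n^{N-1}\le (am_1)^2V .$$
So only finitely many integer matrices $(b_n(A_i,A_j))$ occur. ∎

## 3. A positivity lemma

In this section $k$ is algebraically closed of characteristic $p>0$, and $r$ is prime to $p$. An Azumaya algebra of *degree* $r$ has rank $r^2$.

Over a field, the order of a Brauer class divides its index, and the index divides the degree of every finite splitting field. Hence a central simple algebra of degree $r$ and order $r$ is a division algebra. Its order is still $r$ after any field extension of degree prime to $r$.

**Lemma 3.** *Let $\mathcal A$ be an Azumaya algebra of degree $r$ on a smooth connected projective surface $\Sigma$ over $k$. If its class in $\mathrm{Br}(k(\Sigma))$ has order $r$, then $c_2(\mathcal A)\ge0$.*

*Proof.* For a line bundle $P$, the reduced norm is a homogeneous polynomial map
$$H^0(\mathcal A\otimes P)\longrightarrow H^0(P^{\otimes r}).$$
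It vanishes only at the origin, because $\mathcal A$ is generically a division algebra. Since $k$ is algebraically closed, this forces $h^0(\mathcal A\otimes P)\le h^0(P^{\otimes r})$.

The trace form gives $\mathcal A\cong\mathcal A^\vee$. By Riemann–Roch and Serre duality,
$$r^2\chi(\mathcal O_\Sigma)-c_2(\mathcal A)=\chi(\mathcal A)\le h^0(\mathcal A)+h^0(\mathcal A\otimes\omega_\Sigma)\le 1+h^0(\omega_\Sigma^{\otimes r}).$$
So $c_2(\mathcal A)$ has a lower bound depending only on $\Sigma$ and $r$.

Pullback by the absolute Frobenius of $\Sigma$ preserves the hypotheses and multiplies $c_2$ by $p^2$. Thus $p^{2i}c_2(\mathcal A)$ is bounded below as $i\to\infty$, and so $c_2(\mathcal A)\geq0$. ∎

**Lemma 4.** *Let $X$ be a smooth connected projective surface over $k$, with a very ample divisor $H$ and a class $\alpha\in\mathrm{Br}(X)$ of order $r$. Let $C$ be a smooth connected projective curve. If $\mathcal A$ is an Azumaya algebra of degree $r$ and class $\mathrm{pr}_X^*\alpha$ on $X\times C$, then $c_2(\mathcal A)\cdot \mathrm{pr}_X^*H\ge0$.*

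*Proof.* Choose a very ample divisor $G$ on $C$ of degree prime to $r$. For $m\ge1$, Bertini's theorem gives a smooth connected surface $\Sigma\in|m\,\mathrm{pr}_X^*H+\mathrm{pr}_C^*G|$.

The extension $k(\Sigma)/k(X)$ has degree $\deg G$, and $\mathrm{Br}(X)$ injects into $\mathrm{Br}(k(X))$. So Lemma 3 applies to $\mathcal A|_\Sigma$ and gives
$$c_2(\mathcal A)\cdot(m\,\mathrm{pr}_X^*H+\mathrm{pr}_C^*G)\ge0 .$$
Divide by $m$ and let $m\to\infty$. ∎

## 4. The moduli spaces attached to a Tate class

Let $k=\overline{\mathbb F}_q$, and suppose that $X$ is a counterexample to Theorem B. That statement is independent of $\ell$ by [D1], and it is unaffected by finite extensions of $\mathbb F_q$.

### 4.1. Set-up

Fix a very ample divisor $H$ on $X$ and write $H^2=2d$.

**(Q1)** (Deligne [D2].) *A K3 surface over $k$, together with an ample line bundle, lifts to a discrete valuation ring finite and flat over $W(k)$.*

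Such a lift is defined over a finitely generated flat $\mathbb Z_p$-algebra. Every $k$-point of such an algebra lifts to the integers of a finite extension of $\mathbb Q_p$. So, after enlarging $q$, there is a finite extension $K/\mathbb Q_p$, with ring of integers $R$ and residue field $\mathbb F_q$, and a smooth projective lift $(\mathcal X,H)$ over $R$ of the given model of $X$.

Fix an isomorphism $\overline K\cong\mathbb C$ and put $S=\mathcal X_{\mathbb C}$. Choose a prime $\ell\nmid 2p\cdot\operatorname{disc}\mathrm{NS}(X)$. Then
$$\Lambda:=H^2(X,\mathbb Z_\ell(1))=(\mathrm{NS}(X)\otimes\mathbb Z_\ell)\oplus T,\qquad T=\mathrm{NS}(X)^\perp .$$
By smooth and proper base change we identify $\Lambda$ with $H^2(S,\mathbb Z)\otimes\mathbb Z_\ell$. Under this identification, $\mathrm{NS}(S)\subset\mathrm{NS}(X)$.

The Frobenius $F$ is an isometry of $\Lambda$ and has finite order on $\mathrm{NS}(X)$. Since $X$ is a counterexample, some eigenvalue of $F$ on $T$ is a root of unity. Enlarging $K$ and $q$ for the last time, we may assume $T^F\ne0$.

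We can now choose $\gamma\in T^F$, not divisible by $\ell$, satisfying one of the following conditions.

- **Case I.** $\gamma^2=2c$ for a positive integer $c$.
- **Case II.** $\gamma^2=0$ and $\gamma\in(F-1)T_{\mathbb Q}$. In this case put $c=0$.

Indeed, if $T^F$ contains a non-isotropic vector, take a primitive one. Multiplying it by a unit gives Case I, since the positive integers are dense in $\mathbb Z_\ell$ and the squares of units form an open set. Otherwise $T^F$ lies in its own orthogonal complement in $T_{\mathbb Q}$. That complement is $(F-1)T_{\mathbb Q}$, so we are in Case II.

### 4.2. Twisted sheaves

A *twisted sheaf* on a $\mu_r$-gerbe is a coherent sheaf on which $\mu_r$ acts by the standard character. On a smooth surface, its rank is divisible by the order of the Brauer class of the gerbe. If its rank is $r$, its determinant is an ordinary line bundle.

**(Q2)** ([Y, §2], [Li, §2.3]; for mixed characteristic see also [La1] and [La2, Theorem 1.1].) *Consider a $\mu_r$-gerbe on $\mathcal X$, with $p\nmid r$. Fix a Hilbert polynomial for which every semistable twisted sheaf on a geometric fibre is stable. Then the stack of these sheaves is a $\mathbb G_m$-gerbe over a projective $R$-scheme.*

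Next consider the gerbe on $S$ with class $\beta\bmod r$, where $\beta\in H^2(S,\mathbb Z)$, and put $B=\beta/r$. The Mukai lattice is $H^*(S,\mathbb Z)$ with the pairing
$$\langle(a,y,t),(a',y',t')\rangle=y\cdot y'-at'-a't .$$
Write $(a,y,t)^\vee=(a,-y,t)$. Call a vector $x$ *algebraic* if $e^{-B}x\in\mathbb Q\oplus\mathrm{NS}(S)_{\mathbb Q}\oplus\mathbb Q$.

A twisted sheaf $E$ has a rational Chern character and an integral algebraic Mukai vector
$$v(E)=e^B\operatorname{ch}(E)\sqrt{\operatorname{td}_S},\qquad \chi(E,E)=-\langle v(E),v(E)\rangle .$$
We use the sign convention for the class of a gerbe that makes this vector integral.

**(Q3)** (Yoshioka [Y, Theorems 3.16 and 3.19].) *Let $v$ be a primitive algebraic vector of positive rank with $\langle v,v\rangle=2c\ge0$. For a general polarization, the moduli space $M$ of stable twisted sheaves with Mukai vector $v$ is a nonempty irreducible symplectic manifold, deformation equivalent to the Hilbert scheme $S^{[c+1]}$. The Mukai map*
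$$\theta:v^\perp\to H^2(M,\mathbb Z),\qquad \theta(x)=\Big[\mathrm{pr}_{M*}\big(\operatorname{ch}(\mathcal E)\cdot \mathrm{pr}_S^*(e^B\sqrt{\operatorname{td}_S}\;x^\vee)\big)\Big]_{H^2},$$
*is surjective. Its kernel is $0$ if $c>0$ and $\mathbb Zv$ if $c=0$. It carries the Mukai pairing to the Beauville–Bogomolov form $(\ ,\ )$, and algebraic vectors to divisor classes.*

Here $\mathcal E$ is the universal sheaf, which may also be twisted along $M$. Its Chern character is defined up to a factor $e^\lambda$ with $\lambda\in H^2(M,\mathbb Q)$. This factor does not affect $\theta$ on $v^\perp$.

Manifolds of this deformation type satisfy the Fujiki and Riemann–Roch formulas ([GHJ, §23], [EGL]):
$$\int_M x^{2c+2}=(2c+1)!!\,(x,x)^{c+1},\qquad \chi(M,L)=\binom{(L,L)/2+c+2}{c+1}. \tag{2}$$

### 4.3. The construction

With $c$ and $d$ as in §4.1, put
$$N=2c+2,\qquad V=(2c+1)!!\,(2d)^{c+1}.$$

**Proposition 5.** *For every power $r=\ell^n>c+1$ there is a pair $(Y,L)$ of type $(N,V)$, defined over $\mathbb F_q$, with trivial canonical bundle and the following properties. Write $\Lambda_Y=H^2(Y,\mathbb Z_\ell(1))$ and $b(x,x')=\int_Y xx'L^{N-2}$.*

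**(a)** *The module $\Lambda_Y$ is torsion-free. There is an injective $F$-equivariant linear map $\mu:\Lambda_{\mathbb Q}\to(\Lambda_Y)_{\mathbb Q}$ such that $b(D,\mu(\gamma))=0$ for all $D\in\mathrm{NS}(Y)$.*

**(b)** *There is $\eta\in\Lambda_Y$ such that $\Lambda_Y\subset\mathbb Z_\ell\,\eta+\mu(\Lambda)$ and*
$$\xi:=r^2\eta+r\mu(\gamma)$$
*is the class of a divisor.*

**(c)** *If $c=0$, then $\xi=0$. If $c>0$, then $b(\xi,\xi)=-\kappa r^2$ for a positive integer $\kappa$ independent of $r$.*

*Proof.* **Step 1: the moduli space.** The class $\gamma\bmod r\in H^2(X,\mu_r)$ is $F$-invariant. By Hochschild–Serre and proper base change, it comes from a $\mu_r$-gerbe on $\mathcal X$. The Brauer class $\alpha$ of this gerbe has order exactly $r$ on $X$, because $\mathrm{Br}(X)[r]=T/rT$. It also has order $r$ on $S$, because $\mathrm{NS}(S)\subset\mathrm{NS}(X)$.

Hence a torsion-free twisted sheaf of rank $r$ on a geometric fibre has no nonzero subsheaf of smaller rank. It is stable for every polarization, and in particular simple.

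Let $\mathcal Y$ be the moduli space over $R$ of torsion-free twisted sheaves $E$ with
$$\operatorname{rk}E=r,\qquad \det E\cong\mathcal O,\qquad \chi(E,E)=-2c .$$
These conditions fix the Hilbert polynomial. They are open and closed, since $\mathrm{Pic}_{\mathcal X/R}$ is unramified and separated. So $\mathcal Y$ is projective over $R$ by (Q2).

Every such $E$ is locally free. Indeed, its double dual $E'$ is simple, so Serre duality gives
$$2\ge\chi(E',E')=-2c+2r\cdot\operatorname{length}(E'/E).$$
Since $r>c+1$, this forces $E=E'$.

The scheme $\mathcal Y$ is smooth over $R$, by the usual argument of Mukai and Artamkin. An obstruction to deforming $E$ lies in $H^2(\mathcal End\,E)$. Its trace is the obstruction to deforming $\det E\cong\mathcal O$, which vanishes. The trace map $H^2(\mathcal End\,E)\to H^2(\mathcal O)$ is an isomorphism, by Serre duality and the simplicity of $E$.

Put $Y=\mathcal Y_k$ and $M=\mathcal Y_{\mathbb C}$. Choose $\beta\in H^2(S,\mathbb Z)$ with $\beta\equiv\gamma\pmod r$. Then $M$ is the space in (Q3) for
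$$v=\Big(r,\ \beta,\ \frac{\beta^2-2c}{2r}\Big).$$
The last entry is an integer, because $\beta^2$ is even, $r$ is odd and $\beta^2\equiv2c\pmod r$. The vector is primitive, because $\ell\nmid\beta$.

By specialization, $Y$ is connected of dimension $N$, its canonical bundle is trivial, and $\Lambda_Y=H^2(M,\mathbb Z)\otimes\mathbb Z_\ell$ is torsion-free.

**Step 2: cohomology.** The endomorphisms of the universal sheaf form an Azumaya algebra $\mathcal A$ of degree $r$ on $\mathcal X\times_R\mathcal Y$. Define Donaldson's map by
$$\mu(y)=\frac1{2r}\,\mathrm{pr}_{Y*}\big(c_2(\mathcal A)\cdot\mathrm{pr}_X^*y\big),\qquad y\in\Lambda_{\mathbb Q}.$$
It is $F$-equivariant and compatible with specialization. For $D\in \mathrm{NS}(Y)$, the projection formula gives
$$b(D,\mu(\gamma))=\frac1{2r}\,\gamma\cdot\mathrm{pr}_{X*}\big(c_2(\mathcal A)\cdot \mathrm{pr}_Y^*(D\cdot L^{N-2})\big)=0$$
for any line bundle $L$, because the pushforward is a divisor class on $X$ and $\gamma\in T$.

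On $S\times M$ we have $2r\operatorname{ch}_2(\mathcal E)=c_1(\mathcal E)^2-c_2(\mathcal A)$, and $c_1(\mathcal E)$ is pulled back from $M$. Since $(0,y,y\cdot B)^\vee=-e^{-B}y$, it follows that
$$\theta(0,y,y\cdot B)=-\mathrm{pr}_{M*}\big(\operatorname{ch}_2(\mathcal E)\cdot \mathrm{pr}_S^*y\big)=\mu(y). \tag{3}$$
In particular $(\mu(y),\mu(y'))=y\cdot y'$, so $\mu$ is injective. This proves (a).

We have $H\cdot\beta\equiv H\cdot\gamma=0\pmod r$. So $(0,H,H\cdot B)$ and $rv+(0,0,2c)$ are integral algebraic vectors in $v^\perp$. Define line bundles on $M$, and by specialization on $Y$, by
$$L=\theta(0,H,H\cdot B)=\mu(H),\qquad \xi=\theta\big(rv+(0,0,2c)\big).$$
The Mukai pairing gives
$$(L,L)=2d,\qquad(\xi,L)=0,\qquad(\xi,\xi)=-2cr^2 .$$
By (2), $L^N=V$. If $c=0$, then $\xi=\theta(rv)=0$. If $c>0$, polarizing the first formula of (2) gives
$$b(\xi,\xi)=(2c-1)!!\,(2d)^c\,(\xi,\xi).$$
This proves (c), with $\kappa=2c\,(2c-1)!!\,(2d)^c$.

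For (b), write $\gamma=\beta+r\delta$ with $\delta\in\Lambda$. Multiplication by $e^\delta$ is an isometry of the $\ell$-adic Mukai lattice. It sends $v$ to $(r,\gamma,0)$, where the last entry vanishes because $\langle v,v\rangle=\gamma^2$. Hence $\theta'=\theta\circ e^{-\delta}$ maps
$$(r,\gamma,0)^\perp=\{(a,\ y,\ y\cdot\gamma/r)\ :\ a\in\mathbb Z_\ell,\ y\in\Lambda,\ y\cdot\gamma\in r\mathbb Z_\ell\}$$
onto $\Lambda_Y$. Put $\eta=\theta'(1,0,0)$. By (3),
$$\theta'(a,y,y\cdot\gamma/r)=a\eta+\mu(y).$$
Therefore $\Lambda_Y\subset\mathbb Z_\ell\eta+\mu(\Lambda)$, and $\xi=\theta'(r^2,r\gamma,2c)=r^2\eta+r\mu(\gamma)$. This proves (b).

**Step 3: $L$ is defined over $\mathbb F_q$.** The group $\mathrm{Pic}(\mathcal Y_{\overline K})$ injects into $H^2(\mathcal Y_{\overline K},\mathbb Q_\ell(1))$, and $\mu(H)$ is invariant under $\mathrm{Gal}(\overline K/K)$. So $L$ is Galois invariant, and so is its specialization in $\mathrm{Pic}(Y)$. The latter descends to $\mathbb F_q$ because $\mathrm{Br}(\mathbb F_q)=0$.

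**Step 4: $(Y,L)$ has type $(N,V)$.** Let $C\to Y$ be a map from a smooth connected projective curve. By Tsen's theorem it lifts to the moduli stack, so $\mathcal A|_{X\times C}$ has Brauer class $\mathrm{pr}_X^*\alpha$. Lemma 4 gives
$$L\cdot C=\frac1{2r}\,c_2(\mathcal A|_{X\times C})\cdot\mathrm{pr}_X^*H\ge0 .$$
Thus $L$ is nef on $Y$.

It is also nef on $M$. Indeed, if $A$ is relatively ample on $\mathcal Y$, then $mL+A$ is ample on $Y$, and hence on $M$, for all $m\geq0$. Since $L^N=V>0$, the bundle $L$ is big on $M$ as well.

Semicontinuity, Kawamata–Viehweg vanishing on $M$, and (2) now give, for all $m\geq1$,
$$h^0(Y,mL)\ge h^0(M,mL)=\binom{dm^2+c+2}{c+1}\ge\frac{(dm^2)^{c+1}}{(c+1)!}=\frac{Vm^N}{N!}.\qquad ∎$$

## 5. Proof of Theorem B

The numbers $q$, $N$ and $V$ do not depend on $r$. So Corollary 2 applies to the pairs of Proposition 5. Let $r\to\infty$ along the subsequence it provides.

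**Case I ($c>0$).** Let $\Delta\neq0$ be the discriminant of the lattice obtained from $(\mathrm{NS}(Y),b)$ by dividing out the kernel of $b$. By Corollary 2, $\Delta$ is independent of $r$.

For $D\in\mathrm{NS}(Y)$, parts (a) and (b) of Proposition 5 give
$$b(D,\xi)=r^2\,b(D,\eta)\in\mathbb Z\cap r^2\mathbb Z_\ell=r^2\mathbb Z .$$
So $\xi/r^2$ lies in the dual lattice, and $\Delta\xi/r^2$ lies in the lattice itself. Their pairing is therefore an integer. By (c), this pairing equals $-\Delta\kappa/r^2$, which is not an integer for large $r$. This is a contradiction.

**Case II ($c=0$).** The varieties $Y$ are surfaces with trivial canonical bundle, and they are birational over $\mathbb F_q$. By uniqueness of minimal models, they are isomorphic over $\mathbb F_q$. So the finitely generated $\mathbb Z_\ell$-module
$$Q=\Lambda_Y/(F-1)\Lambda_Y$$
is independent of $r$, up to isomorphism.

Since $\xi=0$, we have $\eta=-\mu(\gamma)/r$. The image of $\eta$ in $Q$ is torsion, because $\gamma\in(F-1)T_{\mathbb Q}$.

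On the other hand $F\eta=\eta$, so (b) gives $(F-1)\Lambda_Y\subset\mu(\Lambda)$. Since $\mu$ is injective and $\ell\nmid\gamma$, the order of $\eta$ in $Q$ is at least $r$. The torsion subgroup of $Q$ is finite, so this is a contradiction for large $r$. ∎

## 6. Proof of Theorem A

**(Q4)** (Artin [A, Theorem 1.1 and Corollary 1.3].) *In a family of K3 surfaces over a scheme of finite type over $\mathbb F_p$, the supersingular locus is closed, and the geometric Picard number is constant on each of its connected components.*

Let $X$ be a supersingular K3 surface over an algebraically closed field. It is a base change of the generic fibre of a family of K3 surfaces over an integral scheme of finite type over $\mathbb F_p$. By (Q4), every closed fibre is supersingular and has the same geometric Picard number as $X$. So we may assume that $X$ is a surface over $\overline{\mathbb F}_q$ defined over $\mathbb F_q$.

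Let $\lambda$ be an eigenvalue of geometric Frobenius on $H^2(X,\mathbb Q_\ell)$. It is an algebraic integer, and all its conjugates have absolute value $q$ [D1]. The characteristic polynomial of Frobenius is the same on crystalline cohomology [KM]. So supersingularity says that $\lambda/q$ is a unit at every place above $p$.

Thus $\lambda/q$ is an algebraic integer whose conjugates all have absolute value $1$. By Kronecker's theorem it is a root of unity. All $22$ eigenvalues on $H^2(X,\mathbb Q_\ell(1))$ are therefore roots of unity, and Theorem B shows that $X$ has Picard number $22$. ∎
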